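# Compressed Matrix Multiplication Below the Exponent 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pagh's compressed matrix multiplication approximates the $b$ largest entries of a product of matrices with $N$ nonzeros, with error depending only on the remaining entries. For $b\le N$, the best known time in terms of $N$ and $b$ is $N^{1+o(1)}b^{1/3}$. This is so even for exactly sparse products, and that bound would not improve if $\omega=2$. We give a one-pass algorithm with time $\tilde O((N+b)b^{0.326})$. The time drops to $\tilde O(Nb^{1/4+\varepsilon})$ when $b$ is at most a sufficiently small power of $N$. In particular, sparse matrices with $m$ nonzeros in the input and output can be multiplied in time $\tilde O(m^{1.326})$.

## 1. Introduction

Let $A,B$ be $n\times n$ matrices with $N$ nonzero entries in total, and let $1\le b\le n^2$. Write $\mathrm{tail}_b(C)$ for the Frobenius norm of $C$ after its $b$ entries of largest magnitude are set to zero. *Compressed matrix multiplication* asks for a sparse matrix $\tilde C$ with

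$$\max_{i,j}|\tilde C_{ij}-(AB)_{ij}|\le \mathrm{tail}_b(AB)/\sqrt b. \tag{1}$$

If $AB$ has at most $b$ nonzeros, then (1) forces $\tilde C=AB$.

We work on a word RAM. Entries are integers of magnitude $n^{O(1)}$, which also covers $O(\log n)$-bit fixed-point numbers. The notation $\tilde O$ hides powers of $\log n$.

### Previous results

Pagh [Pag] achieved (1) in one pass and time $\tilde O(N+nb)$. His sketch also estimates each entry without bias, with variance at most $\|AB\|_F^2/b$.

For exactly sparse products, Abboud, Bringmann, Fischer and Künnemann [ABFK] obtained time $O((N+b)^{1.346})$, together with a trade-off for all $N$ and $b$. Bringmann, Fischer and Nakos [BFN] extended these bounds to the guarantee (1) by an adaptive reduction. See [BGGW, Gra] for deterministic algorithms for the exact problem.

The recent bound $\omega\le 9/4$ [OAI] has been extended to rectangular matrices [Uzn, ABZ]. Substituting these extensions into [ABFK, BFN] gives the best bound we know of:

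$$N^{1+o(1)}\,b^{1/3}\qquad(b\le N). \tag{2}$$

Faster dense multiplication cannot improve that analysis, since (2) is also its value when $\omega=2$. In [ABFK] the bound is shown to be optimal under a hypothesis on all-edge triangle problems, and the exponent $4/3$ at $b=N$ is described as likely to be the final answer.

The obstacle at $b=N$ is to compute $n^{3/2}$ prescribed entries of an $n\times\sqrt n$ by $\sqrt n\times n$ product in subquadratic time. Alman and Vassilevska Williams [AV] recently found subquadratic algorithms for prescribed entries of much thinner products. They handle inner dimension up to $n^{0.12}$, which Majdoddin [Maj] extended to $n^{0.172}$. At inner dimension $n^{1/18}$, the time in [AV] is $O(n^{1.9965})$.

### New results

**Theorem 1.** A randomized algorithm computes, with high probability, a matrix $\tilde C$ with $\tilde O(b)$ nonzeros satisfying (1). It can be run in either of the following times:

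- **(a)** $\tilde O\big((N+b)\,b^{0.326}\big)$;
- **(b)** $\tilde O\big(N\,b^{1/4+\varepsilon}+b^{c(\varepsilon)}\big)$, for any fixed $\varepsilon>0$ and a constant $c(\varepsilon)$.

The algorithm makes one pass over the pairs (column $k$ of $A$, row $k$ of $B$) and builds a linear sketch of $AB$ of size $\tilde O(b)$. For any entry, the sketch also gives in time $\tilde O(1)$ an unbiased estimate with variance at most $\|AB\|_F^2/b$.

Part (a) improves (2) polynomially for $b=N^r$ and every $0<r\le1$. Part (b) lowers the exponent of $b$ from $1/3$ to $1/4+\varepsilon$ whenever $b\le N^{1/c(\varepsilon)}$.

**Corollary 2.** If $A$, $B$ and $AB$ have $m$ nonzeros in total, then $AB$ can be computed with high probability in time $\tilde O(m^{1.326})$.

The same method handles the obstacle described above.

**Theorem 3.** Any $n^{3/2}$ prescribed entries of the product of an $n\times\sqrt n$ matrix and a $\sqrt n\times n$ matrix can be computed deterministically in time $O(n^{1.982})$.

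The improvement in Theorem 1 concerns sparse inputs. For dense inputs the known bounds already match rectangular matrix multiplication [BGGW]. Unlike Pagh's algorithm, ours uses modular arithmetic, needs working space $\tilde O(b^{O(1)})$ rather than $\tilde O(b)$, and has very large constants.

### Method and credit

1. We replace Pagh's FFT sketch by a signed combination of two-sided CountSketches [CCF] of all aspect ratios. The combination formula is modeled on Smolyak's sparse grids [Smo]. This reduces the problem, nonadaptively, to products whose output has few cells.
2. We compute prescribed outputs of an auxiliary bilinear map, which is part of a power of a tensor of Strassen [Str]. The plan of using shared products plus a few private products per output is from [AV]; see also [KL]. We use a different identity and compress the private products by a low-degree argument.
3. We reduce matrix multiplication to the auxiliary map. This is a version of the separation lemma of [OAI], as presented in [ABZ]. We prove it by local decoding of Reed–Muller codes, so that a small set of wanted outputs stays small.

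## 2. Preliminaries

Logarithms are binary, and $H$ is the binary entropy function. We write $\langle n_1,n_2,n_3\rangle$ for the multiplication of an $n_1\times n_2$ matrix by an $n_2\times n_3$ matrix, and $\mathrm{MM}(n_1,n_2,n_3)$ for its arithmetic cost. Let $\omega(a_1,a_2,a_3)$ be the exponent of $\langle M^{a_1},M^{a_2},M^{a_3}\rangle$ over $\mathbb Q$. This function is symmetric and convex [LR]. We omit the rounding of matrix dimensions.

We use three known results.

**Fact A** ([ABZ, Theorem 1.2], following [OAI, Uzn]). For $a_1,a_2,a_3>0$,

$$\omega(a_1,a_2,a_3)\le\frac{(a_1a_2+a_2a_3+a_3a_1)^2}{4a_1a_2a_3}.$$

In one range the cited theorem gives the sum of the two largest arguments instead. That sum is at most the expression above, by the AM–GM inequality. Theorem 1(b) does not use Fact A.

**Fact B** ([BS]). An arithmetic circuit for a polynomial can be converted in linear time into a circuit, larger by a constant factor, for all its first partial derivatives.

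**Fact C** ([BCLMO]). Let $\psi_1,\psi_2$ be independent functions, each with 4-wise independent uniform $\pm1$ values. For any real matrix $C$, the sum $Z=\sum_{i,j}\psi_1(i)\psi_2(j)C_{ij}$ satisfies $\mathbb E Z^4\le9(\mathbb EZ^2)^2$.

## 3. The sketch

This section derives Theorem 1 from the next proposition, which is proved in Section 5.

**Proposition 4.** Let $U$ be $D\times n$ and $V$ be $n\times D'$, with $DD'\le M$ and at most $N$ nonzeros in total. Then $UV$ can be computed deterministically, in one pass over the inner index, in either of the times

- (a) $\tilde O((N+M)M^{0.326})$;
- (b) $\tilde O(NM^{1/4+\varepsilon}+M^{c(\varepsilon)})$, for any fixed $\varepsilon>0$.

### 3.1 Estimating one entry

Let $C$ be a real $n\times n$ matrix and let $b'\ge1$. Let $\ell$ be the least positive integer with $2^\ell\ge2\ell b'$, so that $2^\ell=O(b'\log 2b')$. Independently choose four functions

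$$h_1,h_2:[n]\to\{0,1\}^\ell,\qquad \chi_1,\chi_2:[n]\to\{\pm1\},$$

each with pairwise independent uniform values. Let $h^{a}$ denote the first $a$ bits of $h$. For $a+c\in\{\ell-1,\ell\}$, form the $2^a\times2^c$ table

$$\Gamma_{a,c}[u,v]=\sum_{i:\,h_1^a(i)=u}\ \sum_{j:\,h_2^c(j)=v}\chi_1(i)\chi_2(j)C_{ij}.$$

The estimator is

$$\hat C_{ij}=\chi_1(i)\chi_2(j)\Big(\sum_{a+c=\ell}\Gamma_{a,c}[h_1^a(i),h_2^c(j)]-\sum_{a+c=\ell-1}\Gamma_{a,c}[h_1^a(i),h_2^c(j)]\Big).$$

**Lemma 5.** The estimator is unbiased and has variance at most $\|C\|_F^2/b'$. If $b'=20000b$, then with probability at least $7/8$,

$$|\hat C_{ij}-C_{ij}|\le\mathrm{tail}_b(C)/(48\sqrt b). \tag{3}$$

*Proof.* Fix a position $(i',j')$. Let $I_a$ indicate the event $h_1^a(i')=h_1^a(i)$, and let $J_c$ indicate $h_2^c(j')=h_2^c(j)$. Both sequences start at $1$ and are nonincreasing. The coefficient of $C_{i'j'}$ in $\hat C_{ij}$ is $\chi_1(i)\chi_2(j)\chi_1(i')\chi_2(j')\,\kappa$, where

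$$\kappa=\sum_{a=0}^{\ell}I_aJ_{\ell-a}-\sum_{a=0}^{\ell-1}I_aJ_{\ell-1-a}
=I_\ell-\sum_{a=0}^{\ell-1}I_a(J_{\ell-1-a}-J_{\ell-a}).$$

At most one of the differences is nonzero, and it then equals $1$. Hence $\kappa\in\{0,\pm1\}$.

If $i'=i$, the sum telescopes and $\kappa=J_\ell$. If $j'=j$, then $\kappa=I_\ell$. If both indices differ, then $\kappa\ne0$ requires $I_aJ_{\ell-1-a}=1$ for some $a<\ell$, which has probability at most $\ell2^{1-\ell}$. So $\kappa=1$ at position $(i,j)$, and $\Pr[\kappa\ne0]\le1/b'$ at every other position.

The signs $\chi_1(i')\chi_2(j')$ at distinct positions are uncorrelated, and they are independent of the hashes. This gives the mean and the variance.

For (3), the probability that one of the $b$ largest entries, other than $(i,j)$, has $\kappa\neq0$ is at most $b/b'$. The error contributed by the remaining entries has second moment at most $\mathrm{tail}_b(C)^2/b'$. By Markov's inequality, (3) fails with probability at most $(1+48^2)b/b'<1/8$. ∎

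With high probability, the median of $O(\log n)$ independent estimators satisfies (3) at all positions. We call this a *median estimate*.

### 3.2 Proof of Theorem 1 from Proposition 4

Let $C=AB$ and $\Delta=\mathrm{tail}_b(C)/\sqrt b$. Call a position *large* if $|C_{ij}|>\Delta$. It suffices to find $\tilde O(b)$ positions that include all large ones. We then output median estimates at those positions and zero elsewhere.

We use a signed version of the dyadic search of [CM]. Assume that $n$ is a power of two. At level $r=0,\dots,\log n$, partition the positions into a $2^r\times2^r$ grid of equal blocks. Perform $O(\log n)$ independent trials. Each trial chooses $\psi_1,\psi_2$ as in Fact C. For every $r$, it keeps sketches giving median estimates for the matrix $C^{(r)}$ of block sums of $\psi_1(i)\psi_2(j)C_{ij}$.

The search keeps the single block at level $0$. At each later level, the candidates are the children of the blocks just kept. Each trial selects the $513b$ candidates of largest estimated magnitude, or all candidates if there are fewer. We keep the union of these selections. The search takes time $\tilde O(b)$.

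Fix a large position, a level and a trial, and let $Z$ be the sum of the block containing that position. Then $\mathbb EZ^2>\Delta^2$. Fact C and the Paley–Zygmund inequality give

$$\Pr[|Z|>\Delta/2]\ge(3/4)^2/9=1/16.$$

Now consider the blocks containing none of the $b$ largest entries of $C$. Their squared sums have expected total at most $b\Delta^2$. So the total is at most $32b\Delta^2$ with probability at least $31/32$.

Both events hold together with probability at least $1/32$. With high probability, therefore, every large position has such a trial at every level, and all median estimates satisfy (3).

In such a trial $\mathrm{tail}_b(C^{(r)})\le6\Delta\sqrt b$, so all estimates at this level have error at most $\Delta/8$. The block of our position has estimated magnitude above $3\Delta/8$. Every block with such an estimate has true magnitude above $\Delta/4$. There are at most $b+512b$ of these blocks, and at most $b$ if $\Delta=0$. So our block is selected whenever it is a candidate. By induction on the level, every large position is kept.

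It remains to compute the $\tilde O(1)$ tables. Each has the form $RCR'^{\,T}=(RA)(BR'^{\,T})$, where $R$ and $R'$ have exactly one nonzero entry, equal to $\pm1$, in each column. The two factors have at most $N$ nonzeros in total and can be formed while reading the input. Each table has $\tilde O(b)$ cells, and all the matrices $R,R'$ are chosen in advance. Applying Proposition 4 to all tables in parallel proves the theorem. ∎

For Corollary 2, run the algorithm with $b=1,2,4,\dots$. Check each answer by Freivalds' random-vector test, in time $\tilde O(N+b)$, and stop at the first accepted answer.

## 4. Prescribed entries of a matrix product

We first work over a prime field $\mathbb F_p$. Costs in Lemmas 6 and 7 count gates of arithmetic circuits.

### 4.1 An auxiliary bilinear map

Fix an integer $s\ge2$, let $\Sigma=\{0,\dots,s-1\}$, and let $m\le L/2$. The bilinear map $S_{L,m}$ has two inputs:

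- a family $f=(f_Q)$ with one function $f_Q:\Sigma^Q\to\mathbb F_p$ for each $m$-element set $Q\subseteq[L]$;
- one function $g:\Sigma^L\to\mathbb F_p$.

It has one output for each $m$-set $Q$ and each $u\in\Sigma^{[L]\setminus Q}$:

$$S(Q,u)=\sum_{v\in\Sigma^Q}f_Q(v)\,g(u,v).$$

Here $(u,v)\in\Sigma^L$ is the combined assignment. So each $Q$ multiplies its own vector by a different flattening of the common array $g$.

For any bilinear map $\mathcal T$, the tensor product $S_{L,m}\otimes\mathcal T$ is given by the same formula. The values of $f$ and $g$ are then left and right inputs of $\mathcal T$, and multiplication is replaced by $\mathcal T$. An *output* always means one scalar coordinate.

**Lemma 6.** Let $p>m$, let $0\le z\le m$ be an integer, and let $0<\eta\le1$ and $t\ge s$. Any $w$ outputs of $S_{L,m}\otimes\langle n_1,n_2,n_3\rangle$ can be computed at cost $L^{O(1)}$ times

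$$\frac{(s+\eta)^L}{\eta^{z}}\,\mathrm{MM}(n_1,n_2,n_3)+\binom Lm s^Ln_1n_2+w\Big(n_2\frac{(t+s-1)^m}{t^{z}}+2^ms^{m-z}\Big).$$

*Proof.* The values of $f$ are $n_1\times n_2$ matrices, and those of $g$ are $n_2\times n_3$ matrices. For $Z\subseteq[L]$ and $j\in\Sigma^L$, put

$$f^Z(j)=\sum_{Q':\,Q'\cap Z=\emptyset}f_{Q'}(j|_{Q'}).$$

This does not depend on $j|_Z$. For every $m$-set $Q$,

$$f_Q(j|_Q)=\sum_{Z\subseteq Q}(-1)^{|Z|}f^Z(j). \tag{4}$$

Indeed, the coefficient of $f_{Q'}$ on the right is $\sum_{Z\subseteq Q\setminus Q'}(-1)^{|Z|}$. It is $1$ if $Q'=Q$ and $0$ otherwise.

Substitute (4) into the definition of $S$. Write $S=S_\le+S_>$ according to whether $|Z|\le z$ or $|Z|>z$. Then

$$S_>(Q,u)=\sum_{v\in\Sigma^Q}F_Q(u,v)\,g(u,v),\qquad\text{where }F_Q=\sum_{Z\subseteq Q,\ |Z|>z}(-1)^{|Z|}f^Z.$$

**Step 1: tables for $f$.** For every $j$ we tabulate all $f^Z(j)$ with $|Z|\le m$, using

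$$f^Z(j)=\sum_{T\subseteq Z}(-1)^{|T|}\sum_{Q'\supseteq T}f_{Q'}(j|_{Q'}),$$

and then all $F_Q(j)$. This takes three subset-sum or superset-sum transforms on the sets of size at most $m$. Each is done one coordinate at a time (Yates's method), with $O(L)$ matrix additions per set. The total cost is $L^{O(1)}\binom Lms^Ln_1n_2$.

**Step 2: shared products, for $S_\le$.** Consider words $\sigma\in(\Sigma\cup\{*\})^L$, and let $|\sigma|$ be the number of stars. Write $\sigma\preceq\rho$ if $\sigma$ is obtained from $\rho$ by replacing zero or more stars with letters. If $\sigma$ has star set $Z$, define

$$\hat f(\sigma)=f^Z(j)\ \text{ for any }j\in\Sigma^L\text{ with }j\preceq\sigma,\qquad \hat g(\sigma)=\sum_{j\in\Sigma^L,\ j\preceq\sigma}g(j).$$

Identify $(Q,u)$ with the word $q$ that has stars on $Q$ and agrees with $u$ elsewhere. Since $f^Z$ does not depend on the coordinates in $Z$,

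$$S_\le(q)=\sum_{\sigma\preceq q,\ |\sigma|\le z}(-1)^{|\sigma|}\hat f(\sigma)\hat g(\sigma).$$

The number of words with at most $z$ stars is

$$\sum_{i\le z}\binom Li s^{L-i}\le(s+\eta)^L\eta^{-z}.$$

On these words, any transform that sums over all $\sigma\preceq\rho$ takes $O(sL)$ additions per word, again one coordinate at a time. For all of these words we compute $\hat g(\sigma)$, then the matrix product $\hat f(\sigma)\hat g(\sigma)$, and finally

$$\Pi(\rho)=\sum_{\sigma\preceq\rho}(-1)^{|\sigma|}\binom{m-|\sigma|}{z-|\sigma|}^{-1}\hat f(\sigma)\hat g(\sigma).$$

The inverses exist because $p>m$. This work accounts for the first term of the bound.

Given $\sigma\preceq q$ with $|\sigma|\le z$, exactly $\binom{m-|\sigma|}{z-|\sigma|}$ words $\rho$ with $z$ stars satisfy $\sigma\preceq\rho\preceq q$. Therefore

$$S_\le(q)=\sum_{\rho\preceq q,\ |\rho|=z}\Pi(\rho).$$

One scalar entry of this sum costs $\binom mz s^{m-z}\le2^ms^{m-z}$ additions.

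**Step 3: private products, for $S_>$.** The indicator functions $[v|_T=e]$, for $T\subseteq Q$ and $e\in(\Sigma\setminus\{0\})^T$, form a basis of the functions on $\Sigma^Q$. To expand a function in this basis, apply the map

$$(\varphi_0,\varphi_1,\dots,\varphi_{s-1})\mapsto(\varphi_0,\varphi_1-\varphi_0,\dots,\varphi_{s-1}-\varphi_0)$$

along each coordinate. We compute the coefficients $c_{Q,u}(T,e)$ of $F_Q(u,\cdot)$ for all $(Q,u)$, within the cost bound of Step 1.

Each summand $f^Z(u,\cdot)$ of $F_Q(u,\cdot)$ depends only on the coordinates in $Q\setminus Z$, and there are fewer than $m-z$ of them. Hence only sets with $|T|<m-z$ occur in the expansion, and

$$S_>(Q,u)=\sum_{|T|<m-z}\ \sum_{e}c_{Q,u}(T,e)\,\hat g(q_{T,e}).$$

Here $q_{T,e}$ is $q$ with the letters $e$ written on $T$. It has $m-|T|$ stars. So $\hat g(q_{T,e})$ is a sum of $s^{m-z-|T|}$ values $\hat g(\rho)$ with $|\rho|=z$, all computed in Step 2.

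One scalar entry of $S_>(Q,u)$ needs only one row of each coefficient and one column of each of these values. Its cost is $O(n_2)$ times

$$\sum_{i<m-z}\binom mi(s-1)^is^{m-z-i}\le\sum_{i=0}^m\binom mi(s-1)^it^{m-z-i}=\frac{(t+s-1)^m}{t^z}.\qquad∎$$

### 4.2 A reduction that preserves sparsity

**Lemma 7.** Let $K=\binom Lm$, let $k\ge2$ be an integer, and let $p\ge2kK^{1/(k-1)}$ be prime. Let $\mathcal T$ be any bilinear map. From $K$ instances of $\langle K,s^m,s^{L-m}\rangle\otimes\mathcal T$ we can form $p^k$ instances of $S_{L,m}\otimes\mathcal T$ such that each original output is minus the sum of $p-1$ new outputs. Forming the new inputs costs $O(kp)$ per coordinate.

*Proof.* Index the $K$ given instances by the $m$-sets $Q$. In instance $Q$, index the inner dimension by $\Sigma^Q$ and the columns by $\Sigma^{[L]\setminus Q}$. Its left input then consists of $K$ rows $X_{Q,i}$, each a function on $\Sigma^Q$. Its right input is a function $g_Q$ on $\Sigma^L$.

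Let $e=\lceil K^{1/k}\rceil$, and choose distinct points $a_Q$ in the grid $\{0,\dots,e-1\}^k\subseteq\mathbb F_p^k$. Let $G$ be the vector-valued polynomial, of degree less than $e$ in each of its $k$ variables, that equals $g_Q$ at $a_Q$ and vanishes at unused grid points. We evaluate $G$ on all of $\mathbb F_p^k$ by interpolating one variable at a time, within the stated cost.

The total degree of $G$ is at most $k(e-1)\le p/2\le p-2$. A univariate polynomial of degree at most $p-2$ sums to zero over $\mathbb F_p$. Hence $G$ sums to zero on every line.

Through each $a_Q$ choose $K$ distinct lines, which is possible because $p^{k-1}\ge K$. Removing $a_Q$ from them leaves disjoint sets $\Lambda_{Q,1},\dots,\Lambda_{Q,K}$ of size $p-1$, with

$$\sum_{\xi\in\Lambda_{Q,i}}G(\xi)=-g_Q.$$

We create one new instance for each $\xi\in\mathbb F_p^k$. Its right input is $G(\xi)$. Its left input has $f_Q=X_{Q,i}$ if $\xi\in\Lambda_{Q,i}$, and $f_Q=0$ if there is no such $i$. Denote its outputs by $S_\xi$. Bilinearity gives

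$$-\sum_{\xi\in\Lambda_{Q,i}}S_\xi(Q,u)=\sum_{v\in\Sigma^Q}\mathcal T\big(X_{Q,i}(v),\,g_Q(u,v)\big).$$

The right side is entry $(i,u)$ of the original instance $Q$. ∎

### 4.3 The resulting algorithm

**Proposition 8.** Fix an integer $s\ge2$ and real constants

$$0<\mu<\lambda/2,\quad 0\le\nu\le\mu,\quad 0<\eta\le1,\quad t\ge s,\quad x_0,d_0,y_0\ge0,\quad\varepsilon>0.$$

Put $x=x_0+\lambda H(\mu/\lambda)$, $\ d=d_0+\mu\log s$, $\ y=y_0+(\lambda-\mu)\log s$, and

$$\begin{aligned}
E_1&=\lambda\log(s+\eta)+\nu\log(1/\eta)+\omega(x_0,d_0,y_0),\\
E_2&=x+d+(\lambda-\mu)\log s,\\
E_3&=d_0+\mu\log(t+s-1)-\nu\log t,\\
E_4&=\mu+(\mu-\nu)\log s.
\end{aligned}$$

Each of the following tasks on integer matrices takes deterministic time

$$\tilde O\big(M^\varepsilon(M^{E_1}+M^{E_2}+wM^{E_3}+wM^{E_4})\big).$$

1. Compute $w$ prescribed entries of the product of an $M^x\times M^d$ matrix and an $M^d\times M^y$ matrix.
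2. Multiply an $M^x\times M^y$ matrix with $w$ nonzeros by an $M^d\times M^x$ matrix on the left, or by an $M^y\times M^d$ matrix on the right.

*Proof.* We may assume that $M$ is large. Fix an integer $r>6\lambda/\varepsilon$ and set

$$L_0=\Big\lceil\frac{\lambda\log M}{r}\Big\rceil,\quad m_0=\Big\lceil\frac{\mu\log M}{r}\Big\rceil,\quad L=rL_0,\quad m=rm_0,\quad z=\lfloor\nu\log M\rfloor.$$

Let $K=\binom{L_0}{m_0}$. Then $K=M^{\Omega(1)}$, and $K^3\le2^{3L_0}=O(M^{\varepsilon/2})$. Put $k=r+1$, and take a prime $p$ with $2kK^{1/r}\le p=O(K^{1/r})$. Since $p=M^{\Omega(1)}$, we have $p>m$. Also, any fixed rational algorithm for dense multiplication is valid modulo $p$.

**Task 1 modulo $p$.** Define

$$\mathcal M=\langle K,s^{m_0},s^{L_0-m_0}\rangle,\qquad\mathcal D=\langle M^{x_0},M^{d_0},M^{y_0}\rangle.$$

By Stirling's formula, $\mathcal M^{\otimes r}\otimes\mathcal D$ is a matrix product whose dimensions are $M^x,M^d,M^y$ up to powers of $\log M$. After cutting into blocks and padding, it suffices to treat this product.

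Add $K-1$ zero instances, and let $\gamma=\lceil p^k/K\rceil=O(K^{1/r})$. We claim that after $i$ rounds the task has been reduced to computing at most $wp^i$ outputs in total from $K\gamma^i$ instances of

$$S_{L_0,m_0}^{\otimes i}\otimes\mathcal M^{\otimes(r-i)}\otimes\mathcal D.$$

This holds for $i=0$. To perform a round, divide the instances into groups of $K$. Apply Lemma 7 to one factor $\mathcal M$ in each group, with $\mathcal T$ the product of all other factors. Pad the resulting $p^k$ instances to $K\gamma$ instances. This proves the claim.

The maps $\mathcal M$ and $S_{L_0,m_0}$ have the same input sizes, so each instance always has input size $\tilde O(M^{x+d}+M^{d+y})$. Forming the inputs of all rounds costs $O(K^3)$ times this size. This is within the bound, since $x+d\le E_2$ and $d+y=\lambda\log s+d_0+y_0\le E_1$.

After $r$ rounds there are $O(K^2)$ instances and $O(Kw)$ wanted outputs. The map $S_{L_0,m_0}^{\otimes r}$ is the part of $S_{L,m}$ that uses only sets $Q$ with $m_0$ elements in each of $r$ blocks of coordinates. Set all other $f_Q$ to zero and apply Lemma 6 to every instance. Its four terms have exponents $E_1,\dots,E_4$, up to an arbitrarily small loss in $E_1$. Recovering the original outputs costs $O(Kw)$ more.

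The circuit is explicit, and its gates are indexed by strings of $O(\log M)$ bits. It can therefore be generated and evaluated with polylogarithmic overhead.

**Task 2 modulo $p$.** Let $V$ be the sparse matrix. Applying Task 1 to its support gives a circuit for $\sum_{i,j}V_{ij}(XY)_{ij}$. The gradient of this polynomial with respect to $Y$ is $X^TV$, and its gradient with respect to $X$ is $VY^T$. Fact B computes both.

**Integers.** Expanding the entries in signed binary reduces either task to $O(\log^2n)$ instances with entries in $\{0,\pm1\}$. Their answers have magnitude $M^{O(1)}$. By Chinese remaindering, a constant number of primes of the size above determines them. Such primes exist by Bertrand's postulate and can be found by a sieve. ∎

## 5. Proofs of Proposition 4 and Theorem 3

By transposing, assume $D\le D'$. Write $D=M^\delta$, so that $\delta\le1/2$ and $D'\le M^{1-\delta}$. Let $\tau=0.326$ in part (a) and $\tau=1/4$ in part (b).

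We split the inner indices as in [YZ, ABFK]. Call $k$ *light* if column $k$ of $U$ has at most $M^\tau$ nonzeros. We add the outer products for light indices directly to the output, in total time $\tilde O(NM^\tau)$.

There are at most $N/M^\tau$ other indices, and there are none unless $\delta>\tau$. We buffer them in batches of $M^\theta$, for a constant $\theta$ chosen below, and pad the last batch. Each batch multiplies an $M^\delta\times M^\theta$ matrix by an $M^\theta\times M^{1-\delta}$ matrix with some number $w$ of nonzeros. Suppose a batch takes time

$$\tilde O(M^{\theta+2\tau}+wM^\tau). \tag{5}$$

There are at most $1+N/M^{\theta+\tau}$ batches, and their values of $w$ sum to at most $N$. The total time is then

$$\tilde O(NM^\tau+M^{\theta+2\tau}). \tag{6}$$

We may round $\delta$ down to a fixed grid in $[\tau,1/2]$ of spacing $\varepsilon'$. To do so, split the rows of $U$ into $O(M^{\varepsilon'})$ groups and pad the columns of $V$. This costs a factor $O(M^{\varepsilon'})$, and only finitely many parameter settings of Proposition 8 are then needed.

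### 5.1 Part (a)

Take $\theta=0.674$, so that $\theta+2\tau=1.326$.

**Case $0.35\le\delta\le0.5$.** Use dense multiplication. Fact A gives

$$\omega(0.35,\,0.674,\,0.65)\le\frac{0.9015^2}{0.61334}<1.3251,\qquad
\omega(0.5,\,0.674,\,0.5)\le\frac{0.924^2}{0.674}<1.267.$$

By convexity, the exponent is below $1.3251$ on the whole interval.

**Case $0.326\le\delta\le0.35$.** Use Task 2 of Proposition 8, with

$$s=2,\quad\lambda=0.4,\quad\mu=0.12,\quad\eta=0.55,\quad t=3 \tag{7}$$

and

$$\nu=0.076+0.625(\delta-0.326),\qquad(x_0,d_0,y_0)=(0.3215,\ \delta-0.12,\ 0.72-\delta).$$

Since $0.3525<0.4H(0.3)<0.3526$, we have $0.674<x<0.6741$, $d=\delta$ and $y=1-\delta$. So the batch fits.

As functions of $\delta$, the exponent $E_1$ is convex and $E_2,E_3,E_4$ are affine. It is therefore enough to check the two endpoints. We use Fact A and the estimates

$$0.4\log2.55<0.5402,\qquad\log(1/0.55)<0.8625,\qquad\log3>1.5849.$$

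| | $\delta=0.326$ | $\delta=0.35$ |
|---|---|---|
| $\nu$ | $0.076$ | $0.091$ |
| $(x_0,d_0,y_0)$ | $(0.3215,\,0.206,\,0.394)$ | $(0.3215,\,0.23,\,0.37)$ |
| $\omega(x_0,d_0,y_0)$ | $<0.7197$ | $<0.7062$ |
| $E_1\le0.5402+0.8625\nu+\omega(x_0,d_0,y_0)$ | $<1.3255$ | $<1.3249$ |
| $E_2=x+\delta+0.28$ | $<1.2801$ | $<1.3041$ |
| $E_3=\delta+0.12-\nu\log3$ | $<0.3256$ | $<0.3258$ |
| $E_4=0.24-\nu$ | $0.164$ | $0.149$ |

In both cases the exponents are below those required by (5) by at least $0.0002$. This margin absorbs sufficiently small $\varepsilon$ and $\varepsilon'$. Now (6) proves part (a).

### 5.2 Part (b)

Let $\mu$ be small, with $1/\mu$ a multiple of $4$. Round $\delta$ down to a multiple of $\mu$ in $[1/4,1/2]$. In Proposition 8 take

$$s=t=2^{\delta/\mu},\quad\eta=2^{-(1-2\delta)/\mu},\quad\lambda=\mu s/\eta,\quad\nu=\delta\mu,\quad(x_0,d_0,y_0)=(0,0,1).$$

Put $\beta=\mu/\lambda=\eta/s=2^{-(1-\delta)/\mu}$, which is less than $1/2$. The inequalities $\beta\log(1/\beta)\le H(\beta)\le\beta\log(1/\beta)+2\beta$ give

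$$1-\delta\le x\le1-\delta+2\mu.$$

Also $d=\delta$ and $y=\lambda\log s-\delta+1$. Choose $\theta=y$. The transposed batch is then an instance of Task 2, with the dense factor on the right.

We have $\omega(0,0,1)=1$ and

$$\lambda\log(s+\eta)=\lambda\log s+\lambda\log(1+\beta)\le\lambda\log s+2\mu.$$

It follows that

$$\begin{aligned}
E_1&\le\lambda\log s+2\mu+\delta(1-2\delta)+1=\theta+2\delta(1-\delta)+2\mu,\\
E_2&=x+\delta+\theta-1\le\theta+2\mu,\\
E_3&\le E_4=\mu+\delta(1-\delta).
\end{aligned}$$

Use $\mu$ as the accuracy parameter in Proposition 8. Since $\delta(1-\delta)\le1/4=\tau$, the bound (5) holds up to a factor $M^{4\mu}$, including the rounding of $\delta$.

Choose $\mu\le\varepsilon/4$. The exponent $\theta$ takes only finitely many values, all bounded in terms of $\varepsilon$. So (6) proves part (b). This completes the proofs of Proposition 4 and Theorem 1. ∎

### 5.3 Proof of Theorem 3

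Use Task 1 of Proposition 8 with $M=w=n^{3/2}$, the parameters (7), and

$$\nu=0.084,\qquad(x_0,d_0,y_0)=(0.3142,\ 0.2134,\ 0.3867).$$

Then $x,y>2/3$ and $d>1/3$, so the given product fits. Fact A gives $\omega(x_0,d_0,y_0)<0.7086$. Hence

$$E_1<1.3213,\qquad E_2<1.281,\qquad E_3<0.3203,\qquad E_4=0.156.$$

For small enough $\varepsilon$, the time is $O(M^{1.3213})=O(n^{1.982})$. ∎
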